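\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exc}{\mathcal E}
\newcommand{\DG}{\mathrm{DG}}
\DeclareMathOperator{\Sing}{Sing}

\title[Regularity of nonlocal $W^{s,1}$-minimizers]{Regularity of nonlocal $W^{s,1}$-minimizers with measurable kernels in Euclidean spaces and Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

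\begin{abstract}
We prove partial regularity for sets minimizing a nonlocal perimeter of order $0<s<1$ in an arbitrary Carnot group of homogeneous dimension $Q$. The kernel is left-invariant and comparable with $d^{-Q-s}$, but only measurable. The boundary has locally finite $(Q-1)$-dimensional measure, and it is an intrinsic $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $Q-2$. In $\R^n$, the singular set is empty if $n=2$ and has dimension at most $n-2-s$ if $n\ge3$. We also prove a strict maximum principle. It follows that $W^{s,1}$-minimizers are locally $\mathrm{BV}$ and can jump only across gaps in their range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 2010, Caffarelli--Roquejoffre--Savin \cite{CRS10} studied sets $E\subset\R^n$ that locally minimize
\[
\int_E\int_{\R^n\setminus E}\frac{dx\,dy}{|x-y|^{n+s}},\qquad 0<s<1.
\]
They proved that $\partial E$ is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-2$. Savin--Valdinoci \cite{SV13} lowered this bound to $n-3$. Both dimension bounds use a monotonicity formula that is special to this kernel. For more general translation-invariant kernels with controlled second derivatives, Cinti--Serra--Valdinoci \cite{CSV19} proved that minimizers have finite classical perimeter and that entire minimizers in $\R^2$ are half-planes.

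Much less is known in metric measure spaces, where the kernel is
\begin{equation}\label{metrickernel}
\frac{1}{\mu(B_{x,y})d(x,y)^s},\qquad B_{x,y}:=B(x,d(x,y))\cup B(y,d(x,y)).
\end{equation}
Kline \cite{Kl25} obtained density and porosity estimates for minimizing sets. Lahti--Li--Nguyen \cite{LLN26} proved a weak Harnack inequality and semicontinuity for minimizing functions, and pointed out that continuity fails because minimizers can jump along nonlocal minimal surfaces. This leaves two basic questions: what do these surfaces look like, and when do jumps occur? The estimates just mentioned do not even show that the surfaces have codimension one. We answer both questions in all Carnot groups, and in particular in all finite-dimensional normed spaces, with no regularity assumption on the kernel.

Let $G$ be a Carnot group with first layer $V_1$, Carnot--Carath\'eodory distance $d$, Haar measure $\mu$ and homogeneous dimension $Q\ge2$; see Subsection \ref{sec:groups}. The case $G=\R^n$, $Q=n$, is included. Write $|x|:=d(0,x)$ and $B_r:=B(0,r)$. Given $\lambda\ge1$, a \emph{kernel} is a measurable function $K$ with
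\begin{equation}\label{kernel}
K(z^{-1})=K(z),\qquad \lambda^{-1}|z|^{-Q-s}\le K(z)\le\lambda|z|^{-Q-s}.
\end{equation}
For every homogeneous left-invariant distance on $G$, the expression \eqref{metrickernel} has the form $K(x^{-1}y)$ with such a $K$. We set
\[
P(E;U):=\frac12\iint_{(G\times G)\setminus(U^c\times U^c)}|\one_E(x)-\one_E(y)|K(x^{-1}y)\,dx\,dy.
\]
A set $E$ is \emph{minimal} in an open set $\Omega$ if, for every open $U\Subset\Omega$, we have $P(E;U)<\infty$ and $P(E;U)\le P(F;U)$ whenever $E\triangle F\subset U$. We always use the representative of $E$ fixed in Lemma \ref{lem:density}.

For a unit vector $\nu\in V_1$, let $t_\nu(x):=\langle x,\nu\rangle$ in exponential coordinates. We call $\{t_\nu<0\}$ a \emph{vertical half-space}. We say that $E$ is \emph{$\eps$-flat in $B(x,r)$}, in the direction $\nu$, if
\[
|t_\nu(y)|\le\eps r\qquad\text{for all }y\in B_r\cap\big((x^{-1}E)\triangle\{t_\nu<0\}\big).
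\]

\begin{theorem}[Flatness implies regularity]\label{thm:flat}
There are $\eps_0,\alpha\in(0,1)$ and $C>0$, depending only on $G,s,\lambda$, with the following property. Let $E$ be minimal and $\eps_0$-flat in $B_1$. Then for each $x\in\partial E\cap B_{1/2}$ there is a unit vector $\nu(x)\in V_1$ such that $E$ is $Cr^\alpha$-flat in $B(x,r)$ in the direction $\nu(x)$, for all $r\le1/2$. Moreover,
\[
|\nu(x)-\nu(y)|\le Cd(x,y)^\alpha\qquad\text{for all }x,y\in\partial E\cap B_{1/2}.
\]
\end{theorem}

This conclusion is what we mean by an \emph{intrinsic $C^{1,\alpha}$ hypersurface}. In $\R^n$ it is the usual notion. We call $x\in\partial E\cap\Omega$ \emph{regular} if $E$ is $\eps_0$-flat in some ball $B(x,r)\subset\Omega$. The remaining points of $\partial E\cap\Omega$ form the set $\Sing E$. Hausdorff measures and dimensions refer to $d$. The following is our main result.

\begin{theorem}[Partial regularity]\label{thm:main}
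Let $E$ be minimal in $\Omega\subset G$.
\begin{enumerate}
\item If $B(x,2r)\subset\Omega$ and $0<\rho\le r$, then $\partial E\cap B(x,r)$ can be covered by $C(r/\rho)^{Q-1}$ balls of radius $\rho$, where $C=C(G,s,\lambda)$. In particular, $\mathcal H^{Q-1}$ is locally finite on $\partial E\cap\Omega$.
\item $\Sing E$ is closed in $\Omega$, and $\dim\Sing E\le Q-2$.
\item Let $G=\R^n$. If $n\ge3$, then $\dim\Sing E\le n-2-s$. If $n=2$, then $\Sing E=\emptyset$, and the only sets that can be minimal in all of $\R^2$ are half-planes, $\emptyset$ and $\R^2$.
\end{enumerate}
\end{theorem}

To our knowledge, both theorems are new in $\R^n$ for kernels satisfying only \eqref{kernel}, and in nonabelian groups even for smooth kernels. In Carnot groups, the minimality of half-spaces was proved in \cite{CDPP21}. For other Euclidean flatness theorems, see \cite{DSeV20} on anisotropic phase transitions, \cite{DSVV26} on almost minimizers and \cite{WW26} on stationary sets. Example \ref{ex:saddle} has a singular set of dimension $Q-3$; we do not know whether the bounds in (b) and (c) are optimal.

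Theorem \ref{thm:flat} is false for the local horizontal perimeter. In the first Heisenberg group, there are perimeter minimizing cones that are arbitrarily close to a vertical half-space and have a discontinuous normal; see \cite{MSV08,Yo20}.

\begin{theorem}[Strict maximum principle]\label{thm:smp}
Let $E\subset F$ be minimal in $\Omega$. If $\partial E\cap\partial F\cap\Omega\ne\emptyset$, then $\mu(F\setminus E)=0$.
\end{theorem}

The contact point may be singular. For the kernel $|z|^{-n-s}$ in $\R^n$, this is a theorem of Dipierro--Savin--Valdinoci \cite{DSaV23}.

Following \cite{LLN26}, a measurable function $u:G\to\R$ is an \emph{$s$-minimizer} in $\Omega$ if its $W^{s,1}(\Omega)$-seminorm is finite and
\begin{equation}\label{minimizer}
\iint\big(|\Delta(u+\eta)|-|\Delta u|\big)K(x^{-1}y)\,dx\,dy\ge0
\end{equation}
for all $\eta\in W^{s,1}(G)$ vanishing outside $\Omega$. Here and below, $\Delta u:=u(y)-u(x)$. We denote the lower and upper approximate limits of $u$ by $u^\wedge$ and $u^\vee$, and its horizontal total variation by $\|Du\|$.

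\begin{corollary}\label{cor:functions}
Let $u$ be an $s$-minimizer in $\Omega$. Then $\{u>\tau\}$ is minimal in $\Omega$ for a.e.\ $\tau$, and the following hold.
\begin{enumerate}
\item $u\in\mathrm{BV}_{\rm loc}(\Omega)$. If $B(x,4r)\subset\Omega$ and $c\in\R$, then
\[
\|Du\|(B(x,r))\le\frac{C(G,s,\lambda)}{r}\int_{B(x,2r)}|u-c|\,d\mu.
\]
\item For every $x\in\Omega$, the set $\{y\in G:u^\wedge(x)<u(y)<u^\vee(x)\}$ has measure zero.
\item If $\Omega$ is bounded, $\one_\Omega\in W^{s,1}(G)$, and the essential range of $u|_{\Omega^c}$ is an interval, then $u$ has a representative that is continuous in $\Omega$.
\end{enumerate}
\end{corollary}

For the standard Euclidean kernel, minimality of level sets and continuity results were obtained in \cite{BDLV20,BDLV25}.

The proofs use no extension problem or monotonicity formula, and never differentiate the kernel. Instead, we compare $E$ with its translates. For Theorem \ref{thm:flat}, we apply an energy estimate to unions of translates of all sizes. This shows that the upper and lower limits of the rescaled boundaries agree almost everywhere, and it replaces the partial Harnack inequality of \cite{CRS10}. For Theorem \ref{thm:main}, a bound on the size of $\partial E$ gives a better bound on the size of $\Sing E$, which in turn improves the bound on $\partial E$.

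Several ideas are borrowed. The iteration over all dyadic scales is from \cite{CRS10}, and the interaction between $E$ and a translate was used to measure monotonicity in \cite{SV13,CSV19}. Our unions of translates are related to the distance surfaces of \cite{CC93} and to sup-convolutions \cite{CC95}. Subsection \ref{sec:DG} adapts the nonlocal De Giorgi method \cite{CCV11,DKP16,Co17}, the incremental quotients of \cite{CC95} and the Liouville approach to rough kernels of \cite{Se15}. We also use Federer's dimension reduction \cite{Fe70}.

\section{Preliminaries}

Implicit constants in $\lesssim$ and $\simeq$ depend only on $G,s,\lambda$, unless we say otherwise. In sequences of minimal sets the kernel may vary, subject to \eqref{kernel}.

\subsection{Carnot groups}\label{sec:groups}\

A Carnot group of step $\kappa$ is a connected, simply connected Lie group with Lie algebra $V_1\oplus\dots\oplus V_\kappa$, where $[V_1,V_i]=V_{i+1}$ and $V_{\kappa+1}=\{0\}\neq V_\kappa$. We identify $G$ with its Lie algebra and fix a scalar product for which the layers are orthogonal. Lebesgue measure $\mu$ is left- and right-invariant. The dilations $\delta_r$ multiply $V_i$ by $r^i$, and $Q=\sum_i i\dim V_i$. The distance $d$ is geodesic, left-invariant and homogeneous. Left translations preserve minimality, and so do dilations if the kernel is rescaled. See \cite{BLU07} for background.

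Let $\varrho$ be the right-invariant Riemannian distance. On bounded sets, $C^{-1}\varrho\le d\le C\varrho^{1/\kappa}$. By scaling, this gives
\begin{equation}\label{conj}
d(gx,x)=|x^{-1}gx|\lesssim|g|^{1/\kappa}R^{1-1/\kappa}\qquad\text{if }|g|,|x|\le R.
\end{equation}

Given a unit vector $\nu\in V_1$, we write $t:=t_\nu$, $H:=\{t<0\}$, $W:=\{t=0\}$ and $W_r:=W\cap B_r$. The function $t$ is a $1$-Lipschitz homomorphism. Lebesgue measure on $W$ is a bi-invariant Haar measure, and $|W_r|=c_\nu r^{Q-1}$ with $c_\nu\simeq1$. The map $(w,\tau)\mapsto w\cdot(\tau\nu)$ from $W\times\R$ onto $G$ preserves measure. We call the curves $\tau\mapsto w\cdot(\tau\nu)$ \emph{$\nu$-lines}. In particular,
\begin{equation}\label{slab}
\mu(B_r\cap\{0<t<\tau\})\simeq r^{Q-1}\min\{\tau,r\}.
\end{equation}

\subsection{Minimal and subminimal sets}\

Let $L(A,B):=\int_A\int_BK(x^{-1}y)\,dy\,dx$. Comparing integrands, we have
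\begin{equation}\label{submod}
P(E\cup F;U)+P(E\cap F;U)\le P(E;U)+P(F;U).
\end{equation}
If $E\triangle F\subset U$, then this becomes an equality when $2L(E\setminus F,F\setminus E)$ is added to the left-hand side. If $E$ is minimal in $\Omega$, then so is $E^c$, and comparison with $E\setminus A$ gives
\begin{equation}\label{cut}
L(A,E^c)\le L(A,E\setminus A)\qquad\text{for }A\subset E,\ A\Subset\Omega.
\end{equation}
The next two lemmas are standard; compare \cite{CRS10,Kl25}.

\begin{lemma}\label{lem:density}
Let $E$ be minimal in $\Omega$. After modification on a null set, $E\cap\Omega$ is open, $\mu(\partial E\cap\Omega)=0$, and
\[
\min\{\mu(B(x,r)\cap E),\mu(B(x,r)\setminus E)\}\gtrsim r^Q
\]
whenever $x\in\partial E$ and $B(x,r)\Subset\Omega$. Also $P(E;B(x,r))\lesssim r^{Q-s}$ for every $B(x,r)\Subset\Omega$.
\end{lemma}

\begin{proof}
Let $A:=E\cap B(x,r)$ and $m(r):=\mu(A)$. Integrating over a ball of measure $2m(r)$ around each point of $A$, and then using \eqref{cut}, we get
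\[
m(r)^{1-s/Q}\lesssim L(A,A^c)\le2L(A,B(x,r)^c)\lesssim\int_A(r-d(x,y))^{-s}\,dy.
\]
The same holds for $E^c$, and the last claim follows. Integration over $r\in(r_1,r_2)$ gives $m(r_1)^{1-s/Q}\lesssim(r_2-r_1)^{-s}m(r_2)$. Iterating along the radii $(1+2^{-i})r/2$, we find $c>0$ such that $m(r)\le cr^Q$ implies $m(r/2)=0$. Now replace $E\cap\Omega$ by the set of points having a neighborhood that is a.e.\ contained in $E$, and use Lebesgue's differentiation theorem.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $E_j$ be minimal in $B_{R_j}$, where $R_j\to\infty$. Then a subsequence converges in $L^1_{\rm loc}(G)$ to a set $E$ that is minimal in $G$. Each compact subset of $E$ lies in $E_j$ for large $j$, and each compact subset of $G\setminus\overline E$ lies in $G\setminus\overline{E_j}$ for large $j$.
\end{lemma}

\begin{proof}
The functions $\one_{E_j}$ are locally bounded in $W^{s,1}$, and so a subsequence converges a.e.\ to some $\one_E\in W^{s,1}_{\rm loc}(G)$. We may assume that $|z|^{Q+s}K_j\to|z|^{Q+s}K$ weakly$^*$ in $L^\infty$. By the coarea formula, $\one_{E_j}$ satisfies \eqref{minimizer} for each compactly supported $\eta\in W^{s,1}(G)$ and large $j$. The expression in parentheses there converges a.e.\ and is dominated by $|\Delta\eta|$. Thus \eqref{minimizer} holds for $\one_E$ and $K$, and the choice $\eta=\one_F-\one_E$ shows that $E$ is minimal. The last claim follows from Lemma \ref{lem:density}.
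\end{proof}

\begin{lemma}\label{lem:two}
Let $E,F$ be minimal in $\Omega$, and put $D:=E\setminus F$ and $D':=F\setminus E$. If $\eta\ge0$ is Lipschitz with compact support in $\Omega$, then
\[
\int_D\int_{D'}\eta(x)K(x^{-1}y)\,dy\,dx\le\int_D\int_D(\eta(x)-\eta(y))_+K(x^{-1}y)\,dy\,dx.
\]
\end{lemma}

\begin{proof}
Let $A:=D\cap\{\eta>\tau\}$. By the coarea formula, $L(A,A^c)<\infty$ for a.e.\ $\tau>0$. Add the inequalities \eqref{cut} for $E$ and $F^c$. The terms $L(A,E\cap F)$ and $L(A,E^c\cap F^c)$ cancel, leaving $L(A,D')\le L(A,D\setminus A)$. Integrate in $\tau$.
\end{proof}

For $\Lambda\ge0$, we say that $F$ is \emph{$\Lambda$-subminimal} in $\Omega$ if
\[
P(F\cup S;U)\le P(S;U)+\Lambda\mu(F\setminus S)\qquad\text{whenever }F\setminus S\subset U\Subset\Omega.
\]

\begin{lemma}\label{lem:union}
Any union of open sets that are $\Lambda$-subminimal in $\Omega$ is $\Lambda$-subminimal in $\Omega$.
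\end{lemma}

\begin{proof}
The union is the union of countably many of the sets, say $F_1,F_2,\dots$. Apply the definition to $F_i$ and $S\cup F_1\cup\dots\cup F_{i-1}$ for successive $i$, and use Fatou's lemma.
\end{proof}

\subsection{The excess}\

Fix $\nu$. For a measurable set $F$, define
\[
m_F(z):=\mu(\{x\notin F:xz\in F\}),\qquad \Exc(F):=2\int_{\{t>0\}}m_F(z)K(z)\,dz.
\]
By right-invariance of $\mu$, we have $m_F(z_1z_2)\le m_F(z_1)+m_F(z_2)$. If $F\triangle F'\subset U$ with $U$ bounded, and $P(F;U)$ and $\Exc(F)$ are finite, then
\begin{equation}\label{excess}
P(F';U)-P(F;U)=\Exc(F')-\Exc(F).
\end{equation}
Indeed, by the symmetry of $K$,
\[
P(F;U)=\int_{\{t>0\}}K(z)\int_{U\cup Uz^{-1}}|\one_F(xz)-\one_F(x)|\,dx\,dz.
\]
Now use $|a|=2a_+-a$, and note that the integral of $\one_F(xz)-\one_F(x)$ over $U\cup Uz^{-1}$ is unchanged when $F$ is replaced by $F'$.

Let $\varphi$ be a compactly supported Lipschitz function on $G$, and let $S:=\{t<\eps\varphi\}$. For small $\eps$, the function $t-\eps\varphi$ increases at rate at least $1/2$ along $\nu$-lines. Hence $P(S;U)<\infty$ for bounded $U$. If $t(z)>0$, $x\notin S$ and $xz\in S$, then
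\[
0\le t(x)-\eps\varphi(x)<\eps(\varphi(xz)-\varphi(x))-t(z),
\]
and so $x$ or $xz$ lies in the support of $\varphi$. Therefore
\begin{equation}\label{mbound}
m_S(z)\le C\eps\min\{|z|,1\}\one_{\{t(z)\le C\eps\min\{|z|,1\}\}}\qquad\text{for }t(z)>0,
\end{equation}
where $C$ depends also on the Lipschitz constant of $\varphi$ and on a ball containing its support. By \eqref{slab}, it follows that $\Exc(S)\le C\eps^2$.

In the next lemma, $t_j$ and $\Exc_j$ correspond to a direction $\nu_j$ and a kernel $K_j$. If $\nu_j\to\nu$, we choose rotations $O_j\to{\rm id}$ of $V_1$ with $O_j\nu=\nu_j$, extend them linearly by the identity on the other layers, and use the coordinates
\begin{equation}\label{coord}
\Phi_j(w,h):=(O_jw)\cdot(\eps_jh\nu_j),\qquad(w,h)\in W\times\R.
\end{equation}
In these coordinates, $d\mu=\eps_j\,dw\,dh$.

\begin{lemma}\label{lem:quadratic}
Let $\eps_j\to0$ and $\nu_j\to\nu$. After passing to a subsequence, there is a function $k$ on $W\times(0,\infty)$, with $\lambda^{-1}\le|\zeta|^{Q+s}k(\zeta,h)\le\lambda$, such that
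\[
\frac{\Exc_j(\{t_j<\eps_j\varphi_j\})}{\eps_j^2}\to\mathcal J(\varphi):=2\int_W\int_W\int_0^\infty(\varphi(w\zeta)-\varphi(w)-h)_+k(\zeta,h)\,dh\,d\zeta\,dw
\]
whenever the $\varphi_j$ are uniformly Lipschitz, are supported in a fixed ball, and converge uniformly to $\varphi$.
\end{lemma}

\begin{proof}
Write $z=\Phi_j(\zeta,h)$, and let $|\zeta|^{Q+s}k(\zeta,h)$ be a weak$^*$ limit of $|z|^{Q+s}K_j(z)$. With $S_j:=\{t_j<\eps_j\varphi_j\}$ and $x=\Phi_j(w,a)$, we have for fixed $\zeta$ and $h>0$ that
\[
\frac{m_{S_j}(z)}{\eps_j}=\int_W\int_\R\one_{\{\varphi_j(x)\le a<\varphi_j(xz)-h\}}\,da\,dw\to\int_W(\varphi(w\zeta)-\varphi(w)-h)_+\,dw.
\]
By \eqref{mbound}, for large $j$ we have $|z|\simeq|\zeta|$ wherever $m_{S_j}(z)\neq0$. Thus $\eps_j^{-1}m_{S_j}(z)|z|^{-Q-s}$ is dominated by
\[
C\min\{|\zeta|,1\}|\zeta|^{-Q-s}\one_{\{h\le C\min\{|\zeta|,1\}\}},
\]
which is integrable on $W\times(0,\infty)$ because $s<1$. Hence it converges in $L^1$, and the claim follows.
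\end{proof}

The next estimate is linear in the flatness and requires only one-sided minimality. The latter feature will allow us to apply it to unions of translates.

\begin{lemma}\label{lem:translate}
Let $R,N\ge1$. There are $c,C>0$, depending only on $R,N,G,s,\lambda$, such that the following holds for $\eps\le c$. If $F$ is $N\eps$-subminimal in $B_{R/3}$ and
\begin{equation}\label{strip}
F\triangle H\subset B_{2R}\cap\{|t|\le N\eps\},
\end{equation}
then
\[
\mu\big((gF\setminus F)\cap B_{R/6}\big)\le C\eps|g|^{s/\kappa}\qquad\text{whenever }|g|\le c\text{ and }t(g)\le0.
\]
\end{lemma}

\begin{proof}
Choose a compactly supported Lipschitz function $\varphi$ with $|\varphi|\le2N$, such that $\varphi=-2N$ on $B_{R/5}$, $\varphi=2N$ on $B_{2R}\setminus B_{R/4}$, and $\varphi\ge0$ outside $B_{R/4}$. Let $S:=\{t<\eps\varphi\}$ and $F':=F\cup S$. Then $F\setminus S\subset B_{R/4}$, $\mu(F\setminus S)\le C\eps$, and $F'=F$ in $B_{R/5}$. By subminimality and \eqref{excess},
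\begin{equation}\label{cacc}
\Exc(F')\le\Exc(S)+C\eps^2\le C\eps^2.
\end{equation}

\emph{Right translations.} Write $m:=m_{F'}$ and $m^*(h):=\mu(\{x\in B_R\setminus F':xh\in F'\})$. We claim that
\begin{equation}\label{right}
m^*(h)\le C\eps\rho^s\qquad\text{if }t(h)\ge0\text{ and }|h|\le\rho\le1.
\end{equation}
Put $\tau:=\eps\rho$, and let $|z|\le2\rho$ with $t(z)\ge\tau$. Average the inequality $m(z)\le m(z_1)+m(z_1^{-1}z)$ over $z_1\in B_\rho\cap\{0<t<\tau\}$. Both $z_1$ and $z_1^{-1}z$ lie in $B_{3\rho}\cap\{t>0\}$, so \eqref{slab} and \eqref{cacc} give
\[
m(z)\le\frac{C\eps^2\rho^{Q+s}}{\tau\rho^{Q-1}}=C\eps\rho^s.
\]
Let $e:=\tau\nu$. On each $\nu$-line, the integral of $\one_{F'}(y)-\one_{F'}(ye)$ equals $\tau$. Hence the set $\{y\in F'\cap B_{R+1}:ye\notin F'\}$ has measure at most $m(e)+C\tau$. It follows that $m^*(h)\le m(he)+m(e)+C\tau$, which proves \eqref{right}.

\emph{Left translations.} By \eqref{conj}, we have $|x^{-1}g^{-1}x|\le\rho:=C|g|^{1/\kappa}$ on $B_R$. We choose $c$ so small that $\rho\le1/100$. Let $x\in(gF\setminus F)\cap B_{R/6}$, so that $x\notin F'$ and $g^{-1}x\in F'$. For $h\in W_\rho$, the set of such $x$ with $g^{-1}xh\notin F'$ has measure at most $m^*(h^{-1})$. For the other $x$, we write
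\[
g^{-1}xh=x\cdot(\tau_0\nu)\cdot h'\in F',\qquad\tau_0:=-t(g)\in[0,\rho].
\]
For fixed $x$, the map $h\mapsto h'$ is a left translation of $W$ that takes $W_\rho$ into $W_{3\rho}$. Averaging over $h$ and using Fubini's theorem, we bound the measure in the statement by
\[
\frac1{|W_\rho|}\left(\int_{W_\rho}m^*(h^{-1})\,dh+\int_{W_{3\rho}}m^*((\tau_0\nu)h')\,dh'\right)\overset{\eqref{right}}{\le}C\eps\rho^s.\qedhere
\]
\end{proof}

\subsection{A De Giorgi class}\label{sec:DG}\

Let $v$ be a continuous function on $W$ with $\int_W|v|(1+|w|)^{-Q-s}\,dw<\infty$. For an open set $U\subset W$, we write $v\in\DG_\Lambda(U)$ if
\begin{equation}\label{DG}
\begin{split}
&\int_W\int_W\frac{\eta(x)^2(v-c)_+(x)(v-c)_-(y)}{d(x,y)^{Q+s}}\,dx\,dy\\
&\qquad\le\lambda^2\int_W\int_W\frac{(v-c)_+(x)(v-c)_+(y)(\Delta\eta)^2}{d(x,y)^{Q+s}}\,dx\,dy+\lambda\Lambda\int_W\eta^2(v-c)_+
\end{split}
\end{equation}
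for all $c\in\R$ and all Lipschitz $\eta$ with compact support in $U$. Here $a_-:=\max\{-a,0\}$. We also put
\[
T(v):=\int_{W\setminus W_4}(v-1)_+|w|^{-Q-s}\,dw.
\]

\begin{lemma}\label{lem:sup}
For each $\theta\in(0,1)$ there is $\delta>0$ with the following property. If $v\in\DG_1(W_4)$, $v\le1$ in $W_4$, $T(v)\le1$ and $\int_{W_2}v_+\le\delta$, then $v\le\theta$ in $W_1$.
\end{lemma}

\begin{proof}
Let $c\ge0$ and $1\le\rho<\rho'\le3$, and let $\eta$ be a cutoff function between $W_\rho$ and $W_{\rho'}$. On the right-hand side of \eqref{DG}, we may assume by symmetry that $x\in W_{\rho'}$. The first three hypotheses then give
\begin{equation}\label{DG2}
\int_{W_\rho}(v-c)_+(x)\int_W\frac{(v-c)_-(y)}{d(x,y)^{Q+s}}\,dy\,dx\lesssim\frac{1}{(\rho'-\rho)^2}\int_{W_{\rho'}}(v-c)_+.
\end{equation}
Let $c_i:=\theta(1-2^{-i})$, $\rho_i:=1+2^{-i}$ and $Y_i:=\int_{W_{\rho_i}}(v-c_i)_+$. We may assume that all $Y_i>0$. Define $r_i$ by $\theta2^{-i-1}|W_{r_i}|=2Y_i$, and suppose that $r_i\le2^{-i-1}$. Since
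\[
(v-c_{i+1})_-\ge\theta2^{-i-1}-(v-c_i)_+,
\]
the integral of $(v-c_{i+1})_-$ over $xW_{r_i}$ is at least $Y_i$ for each $x\in W_{\rho_{i+1}}$. Thus \eqref{DG2} yields $Y_{i+1}Y_ir_i^{-Q-s}\lesssim4^iY_i$, and so
\[
Y_{i+1}\le C_\theta^{\,i+1}Y_i^{(Q+s)/(Q-1)}.
\]
Choose $b$ large and then $\delta$ small. By induction, $Y_i\le\delta b^{-i}$ and $r_i\le2^{-i-1}$ for all $i$. Hence $Y_i\to0$.
\end{proof}

\begin{lemma}\label{lem:holder}
There is $\beta=\beta(G,s,\lambda)\in(0,s)$ such that the following holds. If $\pm v\in\DG_0(W)$ and $|v(w)|\le(1+|w|)^\gamma$ with $0\le\gamma\le1+s/2$, then
\[
|v(x)-v(y)|\lesssim R^{\gamma-\beta}d(x,y)^\beta\qquad\text{for }R\ge1\text{ and }x,y\in W_R.
\]
\end{lemma}

\begin{proof}
We first show that, for some small $\theta>0$, the conditions
\[
u\in\DG_0(W),\quad u\le1\text{ in }W_4,\quad T(u)\le\theta,\quad|\{u\le0\}\cap W_1|\ge\tfrac12|W_1|
\]
imply $u\le1-\theta/2$ in $W_1$. The function $\tilde u:=1+(u-1)/\theta$ satisfies \eqref{DG2}, and $\tilde u_-\ge1/\theta-1$ on half of $W_1$. Taking $c=0$, $\rho=2$ and $\rho'=3$, we get $\int_{W_2}\tilde u_+\lesssim\theta$. For small $\theta$, Lemma \ref{lem:sup} gives $\tilde u\le1/2$ in $W_1$, as required.

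Next we construct nested intervals $I_i\supset v(W_{4^{-i}})$ of length $2A4^{-i\beta}$, starting from $I_0=[-A,A]$ with $A\ge4$. Given $I_i$ with midpoint $a_i$, let
\[
u(w):=A^{-1}4^{i\beta}\big(v(\delta_{4^{-i-1}}w)-a_i\big).
\]
Then $|u|\le1$ in $W_4$. Since the intervals are nested and $0\in I_0$, outside $W_4$ we have
\[
|u(w)|-1\le2(|w|^\beta-1)+A^{-1}4^{i\beta}|v(\delta_{4^{-i-1}}w)|\one_{\{|w|\ge4^{i+1}\}}.
\]
Hence $T(\pm u)\le\theta$ if $\beta$ is small and $A$ is large, independently of $i$. The first paragraph applies to $u$ or to $-u$, and gives $I_{i+1}$ provided that $4^{-\beta}\ge1-\theta/4$. Thus $|v(w)-v(0)|\lesssim|w|^\beta$ in $W_1$. Applying this to a constant multiple of $R^{-\gamma}v(x\delta_{2R}w)$ proves the lemma.
\end{proof}

From now on, we fix $\alpha:=\beta/3$.

\begin{lemma}\label{lem:liouville}
Let $f$ be continuous on $W$, with $f(0)=0$ and $|f(w)|\le C(1+|w|)^{1+\alpha}$. Suppose that for every $g\in W$, the function $f_g(w):=f(gw)-f(w)$ satisfies $\pm f_g\in\DG_0(W)$. Then $f(w)=\langle p,w\rangle$ for some $p\in V_1\cap W$.
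\end{lemma}

\begin{proof}
Fix $g$; constants may depend on $f$ and $g$. Suppose that $|f_g(w)|\le C(1+|w|)^\gamma$, as is the case for $\gamma=1+\alpha$. For $R\ge1$, $w\in W_R$ and $N:=\lceil R^{1-\alpha}\rceil$, write
\[
Nf_g(w)=f(g^Nw)-f(w)-\sum_{i=0}^{N-1}\big(f_g(g^iw)-f_g(w)\big).
\]
By \eqref{conj}, we have $d(g^iw,w)\le CR^{1-\alpha/\kappa}$. Lemma \ref{lem:holder} therefore gives
\[
|f_g(w)|\le C\big(R^{2\alpha}+R^{\gamma-\alpha\beta/\kappa}\big).
\]
After finitely many repetitions, we may take $\gamma=2\alpha<\beta$. Letting $R\to\infty$ in Lemma \ref{lem:holder}, we see that $f_g$ is constant. Thus $f$ is a continuous homomorphism, and hence linear in exponential coordinates. It vanishes on $V_i$ for $i\ge2$ because $1+\alpha<2$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:flat}}\

The theorem follows by iteration from the next proposition. We write $t_j:=t_{\nu_j}$ and $H_j:=\{t_j<0\}$.

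\begin{proposition}\label{prop:blowup}
Let $E_j$ be minimal in $B_{R_j}$, where $R_j\to\infty$ and $0\in\partial E_j$. Suppose that $\eps_j\to0$, $\nu_j\to\nu$, and
\begin{equation}\label{growth}
|t_j(x)|\le C_0\eps_j(1+|x|)^{1+\alpha}\qquad\text{for all }x\in E_j\triangle H_j.
\end{equation}
Then there is $p\in V_1$ such that, along a subsequence,
\[
\sup_{x\in\partial E_j\cap B_1}|t_j(x)-\eps_j\langle p,x\rangle|=o(\eps_j).
\]
\end{proposition}

\begin{proof}
Pass to a subsequence for which Lemma \ref{lem:quadratic} holds and the sets
\[
\{(x,t_j(x)/\eps_j):x\in\partial E_j\}
\]
converge in the sense of Kuratowski to a closed set $\Gamma\subset W\times\R$. By \eqref{growth}, the fiber of $\Gamma$ over each $w\in W$ is nonempty and bounded by $C_0(1+|w|)^{1+\alpha}$. Denote its maximum by $f^+(w)$ and its minimum by $f^-(w)$. Then $f^+$ and $-f^-$ are upper semicontinuous.

\emph{Step 1: truncation.} Fix a large $R$ and then a large $N=N(R)$. For large $j$, consider the open set
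\[
E_j':=(E_j\cap B_R)\cup(H_j\setminus\overline{B_R})\cup\{t_j<-N\eps_j\}.
\]
It agrees with $E_j$ in $B_R$, and $E_j'\triangle H_j\subset\overline{B_R}\cap\{|t_j|\le N\eps_j\}$. Suppose that we change both $E_j$ and $E'_j$ on the same set $A\subset B_{R/2}$. The two resulting changes of perimeter differ by at most $2L(A,E_j\triangle E_j')$. By \eqref{growth} and \eqref{slab}, applied in dyadic annuli, this is at most $\Lambda_R\eps_j\mu(A)$, where
\[
\Lambda_R:=CR^{\alpha-s}
\]
and $C$ is independent of $R$ and $j$. We assume $R$ so large that $\Lambda_R\le1$. By the minimality of $E_j$ and \eqref{submod}, the set $E_j'$ is $\Lambda_R\eps_j$-subminimal in $B_{R/2}$. This construction, and those below, apply equally to $G\setminus\overline{E_j}$ with the direction $-\nu_j$.

\emph{Step 2: $f^+=f^-$ almost everywhere.} Define
\[
U_r:=B_r\cap\{t_j\le0\},\qquad F_{j,r}:=\bigcup_{g\in U_r}gE_j'.
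\]
For $r\le1$, the set $F_{j,r}$ contains $E_j'$ and satisfies \eqref{strip}. By Lemma \ref{lem:union}, it is $\Lambda_R\eps_j$-subminimal in $B_{R/3}$.

Let $\{y_i\}$ be a maximal $r/4$-separated subset of $U_{2r}$, and put
\[
g_i:=y_i\cdot\big(\min\{r/4,-t_j(y_i)\}\nu_j\big)\in U_{3r}.
\]
If $y\in U_{2r}$ and $d(y,y_i)<r/4$, then $d(y,g_i)<r$ and $t_j(y)\le t_j(g_i)$. Hence $U_{2r}\subset\bigcup_ig_iU_r$, and so $F_{j,2r}\subset\bigcup_ig_iF_{j,r}$. The number of the points $g_i$ is bounded. For small $r$, Lemma \ref{lem:translate} now gives
\[
\mu\big((F_{j,2r}\setminus F_{j,r})\cap B_{R/6}\big)\le C_R\eps_jr^{s/\kappa}.
\]
We sum over dyadic radii. Since $\bigcap_{r>0}F_{j,r}\subset\overline{E_j'}$ and $\mu(\partial E_j\cap B_R)=0$, we obtain
\begin{equation}\label{envelope}
\mu\big((F_{j,r}\setminus E_j)\cap B_{R/6}\big)\le C_R\eps_jr^{s/\kappa}.
\end{equation}
Let $\widetilde F_{j,r}$ be the corresponding set for the complement. By \eqref{envelope} and its counterpart,
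\[
\mu(F_{j,r}\cap\widetilde F_{j,r}\cap B_{R/6})\le C_R\eps_jr^{s/\kappa}.
\]

Suppose that $w\in W_{R/6}$ and $f^-(w)<h<f^+(w)$. There are points $x_j\in E_j$ with $x_j\to w$ and $t_j(x_j)>\eps_jh$ for large $j$. With $\Phi_j$ as in \eqref{coord}, it follows that $\Phi_j(w,h)x_j^{-1}\in U_r$ for large $j$, and so $\Phi_j(w,h)\in F_{j,r}$. Likewise $\Phi_j(w,h)\in\widetilde F_{j,r}$. By Fatou's lemma,
\[
\int_{W_{R/6}}(f^+-f^-)\,dw\le C_Rr^{s/\kappa}.
\]
Letting $r\to0$ and then $R\to\infty$, we get $f^+=f^-$ a.e.\ in $W$.

\emph{Step 3: Lipschitz envelopes.} Fix $R$ again. For large $M$, let
\[
\varphi_j(x):=\sup_{y\in E_j'}\big(t_j(y)/\eps_j-M\varrho(x,y)\big).
\]
Since $\varrho$ is right-invariant,
\[
\{t_j<\eps_j\varphi_j\}=\bigcup\{gE_j':t_j(g)<-M\eps_j\varrho(g,0)\}.
\]
If $M\eps_j<1$, this union contains the open set $E_j'$, as one sees by taking $g=-\tau\nu_j$ with small $\tau>0$. The translates with $M\varrho(g,0)>2N$ are contained in $\{t_j<-N\eps_j\}\subset E_j'$. Thus the set is a union of $E_j'$ and of translates $gE_j'$ with $g\in U_1$. It is therefore $\Lambda_R\eps_j$-subminimal in $B_{R/3}$, and it agrees with $H_j$ outside $B_{2R}$. In particular, it is unchanged if we multiply $\varphi_j$ by a fixed cutoff function with values in $[0,1]$ that equals $1$ on $B_{2R}$. We do so.

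The functions $\varphi_j$ are now uniformly Lipschitz with respect to $d$, and a subsequence converges uniformly to a function $\varphi^M$. We have $|\varphi^M|\le N$ on $W$, and $\varphi^M\ge f^+$ on $W_R$. In the supremum defining $\varphi_j(w)$, $w\in W$, only points $y$ with $\varrho(w,y)\le3N/M$ and $t_j(y)\ge-2N\eps_j$ matter for large $j$. Moving such a point up its $\nu_j$-line, we reach $\partial E_j'$ within distance $3N\eps_j$. By the upper semicontinuity of $f^+$, it follows that
\[
\varphi^M\to f^+\ \text{ on }W_R,\qquad\varphi^M\to0\ \text{ on }W\setminus\overline{B_R},\qquad\text{as }M\to\infty.
\]
In the same way, the complement gives Lipschitz functions $\psi^M$ on $W$ with $|\psi^M|\le N$, $\psi^M\le f^-$ on $W_R$, and $\psi^M\to f^-\one_{W_R}$ a.e.

Let $\phi\ge0$ be Lipschitz on $W$ and supported in $W_{R/4}$. Extend it to a nonnegative Lipschitz function with compact support in $B_{R/3}$. We test the subminimality of $\{t_j<\eps_j\varphi_j\}$ with $S=\{t_j<\eps_j(\varphi_j-\phi)\}$. The difference of these two sets has measure $\eps_j(\int_W\phi+o(1))$. By \eqref{excess} and Lemma \ref{lem:quadratic}, and by the same argument for the complement,
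\begin{equation}\label{subsuper}
\mathcal J(\varphi^M)\le\mathcal J(\varphi^M-\phi)+\Lambda_R\int_W\phi,\qquad
\mathcal J(\psi^M)\le\mathcal J(\psi^M+\phi)+\Lambda_R\int_W\phi.
\end{equation}

\emph{Step 4: differences of envelopes.} Let $g,g'\in W_{R/8}$, and set
\[
v_1(w):=\varphi^M(gw),\qquad v_2(w):=\psi^M(g'w),\qquad v:=v_1-v_2.
\]
We show that $v\in\DG_{\Lambda_R}(W_{R/8})$. The functional $\mathcal J$ is left-invariant, and
\[
\frac{d}{d\tau}\Big|_{\tau=0}\mathcal J(v_i+\tau\phi)=2\int_W\int_W\Delta\phi\int_0^{(\Delta v_i)_+}k(x^{-1}y,h)\,dh\,dx\,dy.
\]
Extend $k$ to negative $h$ by $k(\zeta,-h):=k(\zeta^{-1},h)$. After symmetrization in $x$ and $y$, the right-hand side equals $\iint\Delta\phi\int_0^{\Delta v_i}k(x^{-1}y,h)\,dh\,dx\,dy$. Hence \eqref{subsuper} gives
\begin{equation}\label{linear}
\int_W\int_Wa(x,y)\,\Delta v\,\Delta\phi\,dx\,dy\le2\Lambda_R\int_W\phi
\end{equation}
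for all Lipschitz $\phi\ge0$ supported in $W_{R/8}$. Here $a(x,y)$ is the mean of $k(x^{-1}y,\cdot)$ between $\Delta v_2$ and $\Delta v_1$, and $a:=d^{-Q-s}$ where these coincide. Thus $\lambda^{-1}\le a\,d^{Q+s}\le\lambda$.

Take $\phi=\eta^2u_+$, where $u:=v-c$. Then
\begin{align*}
\Delta v\,\Delta\phi&=(\Delta(\eta u_+))^2-u_+(x)u_+(y)(\Delta\eta)^2\\
&\quad+\eta(x)^2u_+(x)u_-(y)+\eta(y)^2u_+(y)u_-(x),
\end{align*}
and so \eqref{linear} implies \eqref{DG}.

\emph{Step 5: conclusion.} First take $g=g'=0$. By Steps 2 and 3, the functions $(\varphi^M-\psi^M)/(2N)$ are bounded by $1$ and tend to zero a.e.\ as $M\to\infty$. By Lemma \ref{lem:sup}, they tend to zero uniformly on $wW_1$ whenever $wW_4\subset W_{R/8}$. Since $0\le f^+-f^-\le\varphi^M-\psi^M$ on $W_R$ and $R$ is arbitrary, $f^+=f^-$ everywhere. Thus $\Gamma$ is the graph of a continuous function $f$, with $f(0)=0$.

Now let $M\to\infty$ and then $R\to\infty$ in the inequality \eqref{DG} from Step 4. We use Fatou's lemma on the left. On the right we use dominated convergence, which applies because $f$ grows at most like $|w|^{1+\alpha}$ and $\alpha<s$. Since $\Lambda_R\to0$, we obtain $f(g\,\cdot)-f(g'\,\cdot)\in\DG_0(W)$ for all $g,g'\in W$. By Lemma \ref{lem:liouville}, $f(w)=\langle p,w\rangle$. The claim follows from the definition of $\Gamma$.
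\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We claim that there is $\ell_0$ with the following property. Let $E$ be minimal in $B_1$ with $0\in\partial E$, and let $\ell\ge\ell_0$. If $E$ is $2^{-i\alpha}$-flat in $B_{2^{-i}}$ for $i=0,\dots,\ell$, then this also holds for $i=\ell+1$.

By testing flatness at points of $V_1$, we see that the corresponding directions satisfy
\begin{equation}\label{tilt}
|\nu^{(i)}-\nu^{(i+1)}|\lesssim2^{-i\alpha}.
\end{equation}
Suppose that the claim fails along a sequence $\ell_j\to\infty$. Dilate the counterexamples by $2^{\ell_j}$ to obtain sets $E_j$, and put $\eps_j:=2^{-\ell_j\alpha}$ and $\nu_j:=\nu^{(\ell_j)}$. We may assume that $\nu_j$ converges. Then \eqref{growth} holds for $|x|<2^{\ell_j}$ by \eqref{tilt}, and for the other $x$ because $|t_j(x)|\le|x|$.

Let $p$ be given by Proposition \ref{prop:blowup}, and let $\nu_j'$ be the normalization of $\nu_j-\eps_jp$. Then $|t_{\nu_j'}|=o(\eps_j)$ on $\partial E_j\cap B_1$. From any point of $B_{1/2}\cap(E_j\triangle\{t_{\nu_j'}<0\})$, we can reach $\partial E_j\cap B_1$ along a $\nu_j$-line while increasing $|t_{\nu_j'}|$. Hence $E_j$ is $o(\eps_j)$-flat in $B_{1/2}$. This contradiction proves the claim.

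Now let $E$ be as in the theorem, and let $x\in\partial E\cap B_{1/2}$. If $\eps_0$ is small, then $\delta_2(x^{-1}E)$ satisfies the hypothesis of the claim for $\ell=\ell_0$, and hence for every $\ell$. By \eqref{tilt}, the directions converge to some $\nu(x)$ at the rate $2^{-i\alpha}$. This gives the first assertion. The second follows by comparing the flatness in $B(y,r)$ and in $B(x,2r)$, where $r=d(x,y)$; it is trivial if $r>1/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\

We call a set \emph{entire} if it is minimal in $G$. A \emph{blow-up} of $E$ at $x$ is a limit of $\delta_{1/r_j}(x^{-1}E)$ with $r_j\to0$. By Lemma \ref{lem:compact}, blow-ups exist and are entire. Theorem \ref{thm:flat} has the following consequences.

First, $\Sing E$ is closed in $\Omega$, and a point is regular if and only if some blow-up there is a vertical half-space. Second, in Lemma \ref{lem:compact}, every limit of points of $\Sing E_j$ belongs to $\Sing E$.

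Third, if $E$ is minimal and $\eps_0$-flat in $B(x,4r)$, then $\partial E\cap B(x,r)$ can be covered by $C(r/\rho)^{Q-1}$ balls of radius $\rho\le r$. Indeed, split this set into boundedly many pieces on each of which
\[
|t_\nu(y^{-1}y')|\le d(y,y')/2
\]
for some fixed $\nu$. The $\rho$-neighborhood of a piece meets each $\nu$-line in a set of diameter at most $6\rho$, and so it has measure $\lesssim\rho r^{Q-1}$.

For $Q-1\le a\le Q$, let $({\rm N}_a)$ denote the covering statement of Theorem \ref{thm:main}(a) with $C(r/\rho)^a$ balls, for all minimal sets and all kernels satisfying \eqref{kernel}. Note that $({\rm N}_Q)$ is trivial. In this subsection, constants may also depend on $a$.

\begin{lemma}\label{lem:cover}
If $Q-1\le a\le Q$ and $\mathcal H^a(\Sing E)=0$ for every entire $E$, then $({\rm N}_a)$ holds.
\end{lemma}

\begin{proof}
We claim that there is $R\ge4$ such that, whenever $E$ is minimal in $B_R$, the set $\partial E\cap\overline{B_1}$ is covered by at most $R$ balls $B(x_i,r_i)$, with $x_i\in B_2$ and $1/R\le r_i\le1/4$, of the following two kinds. For those of the first kind, $E$ is $\eps_0$-flat in $B(x_i,4r_i)$. Those of the second kind satisfy $\sum r_i^a\le1/2$.

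Otherwise, there are counterexamples $E_j$ with $R=j$, converging to an entire set $E$. Cover the compact set $\Sing E\cap\overline{B_1}$ by finitely many small balls with $\sum r_i^a\le1/2$. Cover the rest of $\partial E\cap\overline{B_1}$ by finitely many small balls such that $E$ is $\eps_0/4$-flat in $B(x_i,8r_i)$. By Lemma \ref{lem:compact}, this cover works for $E_j$ when $j$ is large, a contradiction.

Let $n(\rho)$ be the supremum, over all $E$ minimal in $B_R$, of the least number of balls of radius $\rho$ needed to cover $\partial E\cap B_1$. Since $B(x_i,Rr_i)\subset B_R$, the part of $\partial E$ in a ball of the second kind needs at most $n(\rho/r_i)$ balls. Hence, for $\rho\le1/R$,
\[
\rho^an(\rho)\le C+\frac12\sup_{4\rho\le\rho'\le1}(\rho')^an(\rho').
\]
Thus $\rho^an(\rho)$ is bounded on $(0,1]$. To obtain $({\rm N}_a)$, cover $B(x,r)$ by boundedly many balls of radius $r/R$ centered in it.
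\end{proof}

Elements $z\in V_\kappa$ are central. For such $z$ and a ball $B$, put
\[
I_E(z,B):=L\big((zE\setminus E)\cap B,(E\setminus zE)\cap B\big).
\]
Let $\bar I_E(r,B)$ be the mean of $I_E(z,B)$ over $z\in V_\kappa\cap B_r$.

\begin{lemma}\label{lem:interaction}
Assume $({\rm N}_a)$. Then every entire $E$ satisfies
\begin{equation}\label{Ib}
\bar I_E(r,B_{1/2})\lesssim r^b\qquad\text{for }0<r\le1/10,
\end{equation}
with $b=Q-a$. If $a=Q-1$, we can take $b=2-s$. If in addition $G=\R^n$, we can take $b=2$.
\end{lemma}

\begin{proof}
Let $\mathcal N_r$ be the closed $r$-neighborhood of $\partial E$. By $({\rm N}_a)$,
\begin{equation}\label{tube}
\mu(\mathcal N_r\cap B(x,\rho))\lesssim r^{Q-a}\rho^a\qquad\text{for all }x\in G\text{ and }r,\rho>0.
\end{equation}
Let $\eta:G\to[0,1]$ be $1$-Lipschitz, with $\eta=1$ on $B_1$ and $\eta=0$ outside $B_2$. Let $z\in V_\kappa\cap B_r$. Then $zE\triangle E\subset\mathcal N_r$, and Lemma \ref{lem:two} gives
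\[
I_E(z,B_1)\lesssim\int_{\mathcal N_r\cap B_2}\int_{\mathcal N_r}\frac{\min\{d(x,y),1\}}{d(x,y)^{Q+s}}\,dy\,dx.
\]
The inner integral is bounded. If $a=Q-1$, then by \eqref{tube} it is
\[
\lesssim r^{1-s}+\sum_{i\ge0}r(2^ir)^{-s}\lesssim r^{1-s}.
\]
This proves the first two claims.

Now let $G=\R^n$ and $a=n-1$. For $\theta\in[0,2\pi]$, define
\[
f_\theta(x):=\cos(\theta+\pi\eta(x))z,\qquad F_\theta:=\{x:x-f_\theta(x)\in E\},\qquad E_\theta:=E+(\cos\theta)z.
\]
Then $F_\theta=E_\theta$ outside $B_2$, and $F_\theta=E-(\cos\theta)z$ in $B_1$. Let $\mathbb E$ denote the mean over $\theta$. Fix $x,y$, and write $p:=f_\theta(x)$, $q:=f_\theta(y)$ and $u:=\one_E$. The pairs $(p,q)$ and $(q,p)$ have the same distribution, and $p$ has the same distribution as $(\cos\theta)z$. Therefore
\begin{align*}
\mathbb E\big[|\Delta\one_{F_\theta}|-|\Delta\one_{E_\theta}|\big]
&=\mathbb E\big[(u(x-p)-u(y-q))^2-(u(x-p)-u(y-p))^2\big]\\
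&=\mathbb E\big[(u(x-p)-u(x-q))(u(y-p)-u(y-q))\big].
\end{align*}
The last product vanishes unless both $x-p$ and $y-q$ lie within distance $|p-q|\le\pi r\min\{|x-y|,1\}$ of $\partial E$. The maps $x\mapsto x-f_\theta(x)$ are uniformly bi-Lipschitz. We change variables and use \eqref{tube} at each dyadic scale $|x-y|\simeq\rho$ to get
\[
\mathbb E\big[P(F_\theta;B_2)-P(E_\theta;B_2)\big]\lesssim\sum_{\rho\in2^{\mathbb Z}}\big(r\min\{\rho,1\}\big)^2\rho^{n-1}\rho^{-n-s}\lesssim r^2.
\]
By the equality form of \eqref{submod} and the minimality of $E_\theta$,
\[
P(F_\theta;B_2)-P(E_\theta;B_2)\ge2L(F_\theta\setminus E_\theta,E_\theta\setminus F_\theta)\ge2I_E(2(\cos\theta)z,B_{1/2}).
\]
Keep only those $\theta$ with $\cos\theta\ge1/2$, and average over $z\in B_r$. This gives \eqref{Ib} with $b=2$.
\end{proof}

We call $E$ \emph{ordered} if, for each $z\in V_\kappa$, one of the sets $zE\setminus E$ and $E\setminus zE$ is null. Taking difference quotients, we see that in this case the distributional derivative $Z\one_E$ has a sign for each $Z\in V_\kappa$, and hence is a Radon measure.

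If $G=\R^n$, an ordered set is a half-space, $\emptyset$ or $\R^n$. Indeed, the closed sets $\{Z:Z\one_E\ge0\}$ and $\{Z:Z\one_E\le0\}$ are opposite to each other and cover $\R^n$. So they meet on every great circle, and $\{Z:Z\one_E=0\}$ contains a hyperplane. Thus $\one_E$ is a monotone function of one variable.

\begin{proposition}\label{prop:dimension}
Suppose that \eqref{Ib} holds for all entire sets. If $\kappa\ge2$, suppose also that Theorem \ref{thm:main}\textup{(b)} holds in groups of step $\kappa-1$, for every $\lambda$. Then every minimal set satisfies
\[
\dim\Sing E\le\begin{cases}\max\{Q-s-b,0\}&\text{if }\kappa=1,\\ \max\{Q-s-b,Q-2\}&\text{if }\kappa\ge2.\end{cases}
\]
\end{proposition}

\begin{proof}
Suppose that $\mathcal H^\sigma(\Sing E)>0$ for some $\sigma$ larger than the stated bound. By the density theorem for Hausdorff content \cite[2.10.19]{Fe69}, for $\mathcal H^\sigma$-a.e.\ $x\in\Sing E$ we have
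\[
\limsup_{r\to0}r^{-\sigma}\mathcal H^\sigma_\infty(\Sing E\cap B(x,r))>0.
\]
Since limits of singular points are singular, at each such $x$ there is a blow-up whose singular set has positive $\mathcal H^\sigma$-measure. We apply this observation repeatedly, each time calling the new set $E$. After the first application, $E$ is entire.

\emph{Reduction to an ordered set.} Fix $\delta>0$. By \eqref{Ib}, a disjoint family of balls $B(x,r)\subset B_{1/2}$ with
\[
\bar I_E(r,B(x,r))\ge\delta r^{Q-s}
\]
has at most $C\delta^{-1}r^{b+s-Q}$ members. Since $\sigma>Q-s-b$, the points of $B_{1/4}$ at which this inequality holds for infinitely many $r=2^{-i}$ form an $\mathcal H^\sigma$-null set. The same is true in every ball of radius $1/4$. Comparing an arbitrary radius with the next larger dyadic one, we get
\[
r^{s-Q}\bar I_E(r,B(x,r))\to0\qquad\text{as }r\to0,\text{ for }\mathcal H^\sigma\text{-a.e. }x.
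\]
By the lower bound in \eqref{kernel}, every blow-up $F$ at such a point satisfies
\[
\mu((zF\setminus F)\cap B_\rho)\,\mu((F\setminus zF)\cap B_\rho)=0
\]
for every $\rho$ and a.e.\ $z\in V_\kappa\cap B_\rho$. By continuity in $z$, the set $F$ is ordered. So we may assume that $E$ is ordered. If $\kappa=1$, this contradicts $\Sing E\ne\emptyset$.

\emph{Reduction to an invariant set.} Let $\kappa\ge2$, and let $\omega:=\sum_i|Z_i\one_E|$, where $\{Z_i\}$ is a basis of $V_\kappa$. Since $\omega$ is a Radon measure, the $5$-covering lemma shows that $r^{\kappa-Q}\omega(B(x,r))\to0$ outside a set of dimension at most $Q-\kappa<\sigma$. At such a point, all derivatives $Z_i$ of any blow-up vanish. So we may assume that $E=\pi^{-1}(E')$, where $\pi$ is the projection onto $G':=G/V_\kappa$.

\emph{Passing to the quotient.} The group $G'$ has homogeneous dimension $Q'=Q-\kappa\dim V_\kappa\ge2$. The function $K'(z'):=\int_{\pi^{-1}(z')}K$ satisfies \eqref{kernel} on $G'$, with a new $\lambda$. Let $L'$ be its interaction. We check that $E'$ is entire.

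For a bounded set $A'\subset E'$ and a cube $T\subset V_\kappa$, apply \eqref{cut} to $A:=A'\times T$. This gives
\[
|T|\,L'(A',G'\setminus E')\le|T|\,L'(A',E'\setminus A')+L(A,\pi^{-1}(A')\setminus A).
\]
Suppose that the $V_\kappa$-coordinate of $x\in A$ has Euclidean distance $\ell$ from $\partial T$. Since $A'$ is bounded and $V_\kappa$ is central, the distance from $x$ to $\pi^{-1}(A')\setminus A$ is at least $c\min\{\ell,\ell^{1/\kappa}\}$, with $c$ independent of $T$. The last term is thus at most $C\int_T(\ell^{-s}+\ell^{-s/\kappa})$, which is $o(|T|)$ as the cube grows. Hence $E'$ satisfies \eqref{cut}, and so does its complement. As in Lemma \ref{lem:density}, $E'$ has locally finite nonlocal perimeter. It is minimal among subsets and among supersets, and so it is entire by \eqref{submod}.

Finally, $\pi$ maps balls onto balls of the same radius, so $\Sing E\subset\pi^{-1}(\Sing E')$. By a volume count, a bounded part of the preimage of a ball of radius $r\le1$ is covered by $Cr^{Q'-Q}$ balls of radius $r$. Therefore
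\[
\dim\Sing E\le(Q'-2)+(Q-Q')<\sigma,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on the step $\kappa$. If $({\rm N}_a)$ holds, then Lemma \ref{lem:interaction} and Proposition \ref{prop:dimension} give
\[
\dim\Sing E\le\max\{a-s,Q-2\}
\]
for all minimal sets. By Lemma \ref{lem:cover}, $({\rm N}_{a'})$ then holds with $a':=\max\{a-s/2,Q-1\}$. Starting from $a=Q$, we reach $({\rm N}_{Q-1})$ in finitely many steps. This is (a). Now \eqref{Ib} holds with $b=2-s$, and Proposition \ref{prop:dimension} gives (b).

If $G=\R^n$, then \eqref{Ib} holds with $b=2$, which gives (c) for $n\ge3$. If $n=2$ and $E$ is entire, then by scaling
\[
\bar I_E(\rho,B_R)\lesssim\rho^2R^{-s}\qquad\text{for }R\ge5\rho.
\]
Letting $R\to\infty$, we see that $E$ is ordered, and hence it is a half-plane, $\emptyset$ or $\R^2$. In particular, every blow-up of a planar minimal set at a boundary point is a half-plane. So there are no singular points.
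\end{proof}

\begin{example}\label{ex:saddle}
Let $G$ be the first Heisenberg group, so that $Q=4$. We use coordinates in which
\[
(a,b,c)(a',b',c')=(a+a',b+b',c+c'+ab').
\]
Let $K$ be given by \eqref{metrickernel}, and let $\psi(a,b,c):=c$ and $E:=\{\psi>0\}$. We use a calibration as in \cite{Ca20}. For fixed $x$, the function $z\mapsto\psi(xz)-\psi(x)=c'+ab'$ is odd under the isometric automorphism $(a',b',c')\mapsto(a',-b',-c')$, which preserves $K$. Truncating $K$ near the origin and passing to the limit, we get $\iint\operatorname{sgn}(\Delta\psi)\Delta\eta\,K=0$ for all $\eta\in W^{s,1}(G)$. Since
\[
|\Delta(\one_E+\eta)|\ge|\Delta\one_E|+\operatorname{sgn}(\Delta\psi)\Delta\eta,
\]
the set $E$ is entire. At every point of the horizontal line $\{(0,b,0):b\in\R\}$, its only blow-up is $E$ itself, which is not a vertical half-space. At the other boundary points, the horizontal gradient of $\psi$ is nonzero. Thus $\dim\Sing E=1=Q-3$.
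\end{example}

\subsection{Proof of Theorem \ref{thm:smp}}\

\begin{proof}[Proof of Theorem \ref{thm:smp}]
We may assume that $0\in\partial E\cap\partial F$ and $B_4\subset\Omega$. Suppose that $\mu(F\setminus E)>0$. For $|g|<1$, the set $gE$ is minimal in $B_3$. Put $D:=gE\setminus F$ and $D':=F\setminus gE$. Since translations are continuous in $L^1_{\rm loc}$,
\[
\tau_g:=\int_D(1+|y|)^{-Q-s}\,dy\to0\qquad\text{as }g\to0.
\]
For the same reason, there is $\gamma>0$ such that $\int_{D'}K(x^{-1}y)\,dy\ge2\gamma$ for all $x\in B_2$ and all small $g$.

Let $r_i:=1+2^{-i}$, $m_i:=\mu(D\cap B_{r_i})$ and $b:=2^{(Q+2)/(1-s)}$. We show that $m_i\le\delta b^{-i}$ for all $i$, if first $\delta$ and then $|g|$ are chosen small. This is clear for $i=0,1$. Assume it up to some $i\ge1$. For $x\in B_{r_i}$, we then have
\[
\int_{D\setminus B_{r_{i-1}}}K(x^{-1}y)\,dy\le C\tau_g+C\sum_{l=0}^{i-2}2^{l(Q+s)}m_l\le\gamma.
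\]
Comparing with the ball of measure $m_{i-1}$ centered at $x$, we also have
\[
\int_{D\cap B_{r_{i-1}}}d(x,y)K(x^{-1}y)\,dy\lesssim m_{i-1}^{(1-s)/Q}.
\]
Apply Lemma \ref{lem:two} with a $2^{i+1}$-Lipschitz function $\eta\ge0$ that equals $1$ on $B_{r_{i+1}}$ and vanishes outside $B_{r_i}$. We bound $(\eta(x)-\eta(y))_+$ by $\eta(x)$ if $y\notin B_{r_{i-1}}$, and by $2^{i+1}d(x,y)$ otherwise. This gives
\[
2\gamma\int_D\eta\,d\mu\le\gamma\int_D\eta\,d\mu+C2^im_im_{i-1}^{(1-s)/Q}.
\]
Hence $\gamma m_{i+1}\le C\delta^{(1-s)/Q}m_i\le\gamma m_i/b$, which completes the induction.

Thus $\mu((gE\setminus F)\cap B_1)=0$ for all small $g$. However, there are points $y\in E$ and $y'\notin\overline F$ arbitrarily close to $0$. For $g=y'y^{-1}$, the set $gE\setminus F$ contains a neighborhood of $y'$. This is a contradiction.
\end{proof}

\subsection{Proof of Corollary \ref{cor:functions}}\

\begin{proof}[Proof of Corollary \ref{cor:functions}]
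By convexity and dominated convergence, \eqref{minimizer} holds for all admissible $\eta$ if and only if
\[
\iint\big(\operatorname{sgn}(\Delta u)\Delta\eta+\one_{\{\Delta u=0\}}|\Delta\eta|\big)K(x^{-1}y)\,dx\,dy\ge0
\]
for all admissible $\eta$. Let $E_\tau:=\{u>\tau\}$. The integrand does not decrease when $u$ is replaced by $\one_{E_\tau}$, so $\one_{E_\tau}$ also satisfies \eqref{minimizer}. By the coarea formula, its seminorm in $\Omega$ is finite for a.e.\ $\tau$. For these $\tau$, the set $E_\tau$ is minimal in $\Omega$. We consider only such levels below.

(a) By Theorem \ref{thm:main}(a), for small $\rho$ the $\rho$-neighborhood of $\partial E_\tau$ meets $B(x,r)$ in a set of measure $\lesssim\rho r^{Q-1}$. Approximating $\one_{E_\tau}$ by $(1-d(\cdot,E_\tau)/\rho)_+$, we get $\|D\one_{E_\tau}\|(B(x,r))\lesssim r^{Q-1}$. This variation vanishes unless $\partial E_\tau$ meets $B(x,r)$. Hence, by Lemma \ref{lem:density},
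\[
\|D\one_{E_\tau}\|(B(x,r))\lesssim r^{-1}\min\{\mu(B(x,2r)\cap E_\tau),\mu(B(x,2r)\setminus E_\tau)\}.
\]
Integrate in $\tau$ and use the coarea formula for $\mathrm{BV}$ functions.

(b) If $u^\wedge(x)<\tau<\tau'<u^\vee(x)$, then $x\in\partial E_\tau\cap\partial E_{\tau'}$. By Theorem \ref{thm:smp}, $\mu(\{\tau<u\le\tau'\})=0$. Let $\tau\downarrow u^\wedge(x)$ and $\tau'\uparrow u^\vee(x)$.

(c) Let $I$ be the essential range of $u|_{\Omega^c}$. If $\tau>\sup I$, then $\eta=-\one_{E_\tau}$ belongs to $W^{s,1}(G)$ and vanishes a.e.\ outside $\Omega$. Using it in \eqref{minimizer} for $\one_{E_\tau}$ gives $\mu(E_\tau)=0$. The same argument applies to $-u$, so $u\in I$ a.e. Since $I$ is an interval, (b) forces $u^\wedge=u^\vee$ in $\Omega$.

The rest is the semicontinuity argument of \cite{LLN26}. If $\tau<u^\wedge(x)$, then $E_\tau$ has density one at $x$, and Lemma \ref{lem:density} shows that $u>\tau$ a.e.\ near $x$. So $u^\wedge$ is lower semicontinuous, and likewise $u^\vee$ is upper semicontinuous. Both are finite, because $u\in L^1_{\rm loc}(\Omega)$ and the density estimates make $u$ locally bounded. Thus $u^\wedge=u^\vee$ is continuous in $\Omega$.
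\end{proof}

\end{document}
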